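# Webs in all types: generators on two strands, relations on three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a finite presentation of the monoidal category generated by the fundamental tilting modules of a quantum group. It is uniform in the Lie type and holds over every commutative ring, for every invertible $q$. We apply the result to prove integral quantum symplectic Howe duality in all ranks. We also give a closed-form presentation in type D at generic $q$.

## 1. Introduction

Kuperberg [Ku] asked for generators and relations for the monoidal category of tensor products of fundamental representations of $U_q(\mathfrak g)$. At roots of unity and in positive characteristic, the corresponding problem is to present the category of tilting modules. Bodish and Tubbenhauer [BT1] proved an integral quantum Howe duality between $\mathfrak{sp}_{2n}$ and $\mathfrak{sp}_2$. They proposed a version for $\mathfrak{sp}_{2m}$ as a route to such presentations.

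The best previous results known to me are these.

* **Generic $q$.** Kuperberg's problem is solved in rank at most two [Ku], type A [CKM], type C [BERT] and type B [BER]. The last paper notes that even $D_4$ has not appeared. In type $F_4$ there is a full functor from a diagram category [SW]. The crystal analogue is treated in all types in [AHT].
* **Tilting modules.** Presentations are known in type A [El], in type $C_2$ when $[2]\ne0$ [Bo], and for $O_N$ at $q=1$ in characteristic not two [BT2]. An integral version of type C webs is announced in [BERT].
* **Symplectic skew Howe duality.** It is known for generic $q$ [ST], for $q=1$ [Ho, AR], and for all $q$ when $m=1$ [BT1].

**Theorem A.** *Let $\mathfrak g$ be semisimple, $k$ a commutative ring, and $q\in k^\times$. For each fundamental weight $\varpi_i$, let $T_i$ be a tilting module with highest weight $\varpi_i$ of multiplicity one. The monoidal category $\mathcal F$ of tensor products of the $T_i$ has the finite presentation (R0)–(R3) of Section 3.*

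*Each generator is a morphism into or out of a product of at most two $T_i$. Each relation involves only a product of at most three $T_i$, its reorderings, and products of smaller highest weight.*

For $k=\mathbb C(q)$ this is a complete finite set of generators and relations for Kuperberg's category in every type, including $D_n,F_4,E_6,E_7,E_8$. Over any field, the additive Karoubi envelope of $\mathcal F$ is the category of all tilting modules. The theorem thus covers all roots of unity and, at $q=1$, all simply connected semisimple groups in every characteristic.

The coefficients in the relations are the solutions of explicit finite linear systems. I do not have closed formulas for them in general. In types C and D more can be said.

**Theorem B.** *Let $\Lambda$ be the quantum exterior algebra of [BT1], and let $m\ge2$. For every $k$ and $q$, the integral form of the ıquantum group of type AII quantizing $\mathfrak{sp}_{2m}$ surjects onto $\operatorname{End}_{U_k(\mathfrak{sp}_{2n})}(\Lambda^{\otimes m})$. Over a field, the two actions generate each other's centralizers.*

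**Theorem C.** *Over $\mathbb C(q)$, the relations (D1)–(D4) of Section 6 present the category of tensor powers of the spin module of $U_q(\mathfrak{so}_{2n})$. Every fundamental representation is the image of an explicit idempotent in this category.*

Theorem C is proved independently of Theorem A.

The filtration by highest weights and the double ladders used below come from [El, AST]. The key new ingredient is Proposition 2, which was suggested by the Koszul property of flag varieties [IM, Be]. We prove it at generic $q$ using the centre of the braid group. Canonical bases then carry it to every $k$ and $q$.

## 2. Tilting modules and an exact sequence

### Conventions

Let $\le$ be the dominance order, and normalize short roots to have squared length $2$. For a dominant weight $\lambda=\sum\lambda_i\varpi_i$, put $\ell(\lambda)=\sum\lambda_i$ and $\chi(\lambda)=(\lambda,\lambda+2\rho)$.

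A *module* is a unital module over Lusztig's modified integral form $\dot U_k$ that is free of finite rank over $k$. The coproduct is
$$E_i\mapsto E_i\otimes1+K_i\otimes E_i,\qquad F_i\mapsto F_i\otimes K_i^{-1}+1\otimes F_i .$$
The anti-involution $\wp$ given by $E_i\mapsto q_i^{-1}F_iK_i$ and $F_i\mapsto q_i^{-1}E_iK_i^{-1}$ defines a duality preserving weights and tensor products.

Let $\Delta(\lambda)$ be the Weyl module and $\nabla(\lambda)$ its dual. A module is *good* if it is filtered by $\nabla$'s, *Weyl-filtered* if it is filtered by $\Delta$'s, and *tilting* if it is both. We use three standard facts [Lu, Chapters 27 and 31; Ka].

* **(F1)** $\operatorname{Hom}(\Delta(\lambda),M)$ is the space of singular vectors of weight $\lambda$, meaning those killed by all $E_i^{(r)}$ with $r>0$. Moreover, $\operatorname{Hom}(\Delta(\lambda),\nabla(\mu))=\delta_{\lambda\mu}k$ and $\operatorname{Ext}^1(\Delta(\lambda),\nabla(\mu))=0$.
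* **(F2)** Tensor products of good modules are good.
* **(F3)** If $M$ is good, its weights are at most $\lambda$, and $M_\lambda=k\eta$, then the map $M\to\nabla(\lambda)$ sending $\eta$ to the highest weight vector is surjective with good kernel.

Fix tilting modules $T_i$ with weights at most $\varpi_i$ and with $\varpi_i$-weight space $k\eta_i$. Over a field one can take the indecomposable ones. They also exist over $\mathbb A=\mathbb Z[q^{\pm1}]$, and hence over every $k$. To see this, apply [Cr, Proposition 4.5] to a generalized $q$-Schur algebra [Lu, Chapter 29; Do], and use that finitely generated projective $\mathbb A$-modules are free [Sw].

For a word $w=i_1\cdots i_\ell$, put
$$T_w=T_{i_1}\otimes\cdots\otimes T_{i_\ell},\qquad \eta_w=\eta_{i_1}\otimes\cdots\otimes\eta_{i_\ell},\qquad |w|=\textstyle\sum_a\varpi_{i_a}.$$
Let $p_w:T_w\to\nabla(|w|)$ be the map in (F3). The objects of $\mathcal F$ are the words, and its morphisms are all module maps between the $T_w$. We also allow formal direct sums $P$ of words, and write $T_P$.

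Let $R$ be the braiding that acts by $q^{(\lambda,\mu)}$ on a product of highest weight vectors. Define the *crossing*
$$c_{ij}=q^{-(\varpi_i,\varpi_j)}R:T_{ij}\to T_{ji}.$$
It is defined over $k$ [Lu, Chapter 32] and sends $\eta_{ij}$ to $\eta_{ji}$.

Call a resolution $\cdots\to N_1\to N_0\to N\to0$ *admissible* if all its terms and kernels are good.

**Lemma 1.**

(a) *A good module $N$ has an admissible resolution by modules $T_P$, in which each word has weight at most some weight of $N$.*

(b) *If $N^{(j)}_\bullet\to N^{(j)}$ are finitely many admissible resolutions and $M$ is Weyl-filtered, then $\operatorname{Hom}(M,\bigotimes_jN^{(j)}_\bullet)$ is a resolution of $\operatorname{Hom}(M,\bigotimes_jN^{(j)})$.*

*Proof.* (a) Cover each factor $\nabla(\nu)$ of $N$ by some $p_w$, and lift these maps to $N$ using (F1). Their sum is surjective, and its kernel is filtered by the good modules $\ker p_w$. Iterate.

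(b) Tensoring with a good module preserves admissibility, and $\operatorname{Hom}(M,-)$ is exact on admissible resolutions. So the factors can be replaced by their resolutions one at a time. ∎

### Cutting words

Let $X^\mu$ be the sum of all words of weight $\mu$, and let $T^\mu$ be the corresponding module. Put $p^\mu=\sum_w p_w:T^\mu\to\nabla(\mu)$. Its kernel is good.

Fix $\lambda$ and put $\ell=\ell(\lambda)$. For $C\subset\{1,\dots,\ell-1\}$ of size $r$, cut every word after the positions in $C$. This gives a surjection
$$T^\lambda=\bigoplus T^{\mu_0}\otimes\cdots\otimes T^{\mu_r}\ \longrightarrow\ \nabla_C:=\bigoplus\nabla(\mu_0)\otimes\cdots\otimes\nabla(\mu_r),$$
where the sums run over the possible weights of the blocks. Its kernel $N_C$ is good, and $N_{C'}\subset N_C$ whenever $C\subset C'$.

**Proposition 2.** *Let $M$ be Weyl-filtered with $M_\lambda=0$. Put $H_C=\operatorname{Hom}(M,N_C)$ and $H=H_\emptyset=\operatorname{Hom}(M,T^\lambda)$. Consider*
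$$\bigoplus_{a<b}H_{ab}\longrightarrow\bigoplus_aH_a\longrightarrow H\longrightarrow0,$$
*where the first map sends $h\in H_{ab}$ to $(h,-h)\in H_a\oplus H_b$ and the second is summation. The sequence is exact at $H$ if $\ell\ge3$, and exact in the middle if $\ell\ge4$.*

*Proof.* Form complexes $N_\bullet$ and $\nabla_\bullet$ by placing $C$ in degree $|C|$ and using the simplicial differential. The analogous complex with every term $T^\lambda$ is contractible. Hence the two assertions are equivalent to
$$H_r(\operatorname{Hom}(M,\nabla_\bullet))=0 \tag{1}$$
for $r=1$ and $r=2$, respectively. This condition does not involve the choice of the $T_i$.

*The generic case.* Let $k=\mathbb F(q)$, where $\mathbb F$ is any field and $q$ is an indeterminate. Modules are then semisimple and Weyl modules are simple [APW]. Take the $T_i$ simple and $M=\Delta(\nu)$ with $\nu<\lambda$.

The crossings define an action of the braid group $\langle\sigma_1,\dots,\sigma_{\ell-1}\rangle$ on $T^\lambda$. Its central full twist $\theta$ acts on the $\nu$-isotypic component by $q^{\chi(\nu)-\chi(\lambda)}\ne1$.

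The same applies to each $T^\mu$, and braids identify the top components of the different words. So $p^\mu$ is the projection to the coinvariants of the braid group. Consequently
$$H_C=\sum_{j\notin C}(\sigma_j-1)H .$$
If $\ell\ge3$, each $j$ differs from some $a$, so $H=\sum_aH_a$.

Now let $\ell\ge4$. By linear duality, we must show that functionals $\phi_a\in H_a^*$ which agree on the $H_{ab}$ have a common extension to $H$. Put
$$\psi_j(h)=\phi_a((\sigma_j-1)h)\qquad(a\ne j).$$
This does not depend on $a$. On $H\oplus k$ define
$$\tilde\sigma_j(h,t)=(\sigma_jh,\ t+\psi_j(h)).$$

Extend $\phi_a$ arbitrarily to $H$. Its graph is stable under all $\tilde\sigma_j$ with $j\ne a$, so these operators are simultaneously conjugate to the $\sigma_j\oplus1$. Any two indices avoid some $a$. Hence the $\tilde\sigma_j$ satisfy all the braid relations.

We have obtained an extension of $H$ by the trivial representation. It splits, because $\theta$ is central and acts on $H$ by a scalar other than $1$. The invariant complement is the graph of some $\phi\in H^*$ satisfying $\phi((\sigma_j-1)h)=\psi_j(h)$. This $\phi$ extends every $\phi_a$.

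*The general case.* The dual of $\nabla_\bullet$ is defined over $\mathbb A$. Its terms are sums of tensor products of Weyl modules. Its differentials are signed sums of maps $1\otimes\iota\otimes1$, where $\iota:\Delta(\mu+\mu')\to\Delta(\mu)\otimes\Delta(\mu')$ matches highest weight vectors.

We use three facts about based modules [Lu, 27.1.7, 27.3].

1. Tensor products of Weyl modules are based modules.
2. The maps $1\otimes\iota\otimes1$ send canonical basis vectors to canonical basis vectors.
3. Filtering a based module by isotypic components, starting from the highest, gives subquotients that are direct sums of Weyl modules as based modules.

On these subquotients, each map $1\otimes\iota\otimes1$ therefore has a matrix of zeros and ones.

Dualizing, we find finite complexes $L^\nu_\bullet$ of finitely generated free abelian groups, **independent of $k$ and $q$**, such that $\nabla_\bullet$ is filtered by the complexes $\nabla(\nu)\otimes_{\mathbb Z}L^\nu_\bullet$ with $\nu\le\lambda$. By (F1), $\operatorname{Hom}(M,\nabla_\bullet)$ is filtered by the complexes
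$$\operatorname{Hom}(M,\nabla(\nu))\otimes_{\mathbb Z}L^\nu_\bullet,\qquad \nu<\lambda .$$

The generic case gives $H_r(L^\nu_\bullet\otimes\mathbb F)=0$ for every field $\mathbb F$. Thus $H_r(L^\nu_\bullet)=0$ and $H_{r-1}(L^\nu_\bullet)$ is torsion-free. So $H_r$ vanishes with arbitrary coefficients, which proves (1). ∎

## 3. The presentation

### Generators

The generators are the crossings $c_{ij}^{\pm1}$ and the following vertices. Let $x$ be a word of length one or two, let $\nu<|x|$ be dominant, and fix a word $v$ of weight $\nu$.

* **Splits.** For each vector in a basis of the singular vectors of weight $\nu$ in $T_x$, choose $y:T_v\to T_x$ sending $\eta_v$ to that vector.
* **Merges.** For each map in a basis of $\operatorname{Hom}(T_x,\nabla(\nu))$, choose a lift $y':T_x\to T_v$ through $p_v$.

These exist by (F1), (F3) and duality. Induction on a Weyl filtration of $M$ shows:

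$$\text{every map from a Weyl-filtered }M\text{ to }\ker p_x\text{ factors through the sum of the splits into }x. \tag{2}$$

Let $\mathcal D$ be the strict $k$-linear monoidal category with these generators and the following relations.

**(R0) Isotopy.** The generators $c_{ij}^{\pm1}$ are mutually inverse. For every generator $g:u\to v$ and every letter $i$,
$$c_{v,i}(g\otimes1)=q^{(|u|-|v|,\varpi_i)}(1\otimes g)c_{u,i},\qquad c_{i,v}(1\otimes g)=q^{(|u|-|v|,\varpi_i)}(g\otimes1)c_{i,u}.$$
Here $c_{u,i}$ and $c_{i,u}$ are the evident products of crossings.

Naturality of $R$ gives a functor $\Phi:\mathcal D\to\mathcal F$. A morphism $1\otimes g\otimes1$, with $g$ a generator, is *elementary*. A *web* is a composite of elementary morphisms, and a *braid* is a web made of crossings. We write $\doteq$ for equality up to a power of $q$.

For a set $J$ of positions in $w$, let $\beta_J:w\to w_Jw_{J^c}$ be the positive permutation braid that pulls those letters to the left. An *up move on $J$* is a web $\beta_J^{-1}(y\otimes1)$, where $y$ is a split into $w_J$. A *down move* is a web $(y'\otimes1)\beta_J$. Let
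$$\mathsf u_w:P_w\to w,\qquad \mathsf d_w:w\to P'_w$$
have as components all up moves and all down moves, respectively.

Every statement below has a mirror image, obtained by reversing arrows and exchanging splits with merges and $\Delta$ with $\nabla$. The mirror image has the same proof, with Lemma 1 and Proposition 2 applied to the duals of the $T_i$.

**Lemma 3.** *The following hold in $\mathcal D$.*

(a) *An elementary morphism whose legs all lie in $J$, or all lie outside $J$, slides through $\beta_J$ up to a power of $q$.*

(b) *An up move on an interval is, up to a power of $q$, an elementary split precomposed with a braid.*

(c) *If $J\subset J'$, an up move on $J$ equals $\beta_{J'}^{-1}(f'\otimes1)$ precomposed with a braid, where $f'$ is an up move into $w_{J'}$.*

(d) *Let $f$ be an up move on $J$, and let $A$ be a pair of adjacent positions with $|A\cap J|=1$. For one of the two crossings $\sigma$ on $A$, the web $\sigma f$ is an up move on the set obtained from $J$ by transposing $A$.*

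(e) *Two braids with the same source and target become equal on imposing $c_{ij}=c_{ji}^{-1}$ and $c_{ii}=1$.*

*Proof.* Part (a) is (R0), and (b) is a special case of it.

For (c), let $\beta$ pull $J$ to the left inside $J'$, and let $\beta'$ pull $J'\setminus J$ to the left inside $J^c$. Then $(\beta\otimes1)\beta_{J'}=(1\otimes\beta')\beta_J$, since both sides are reduced expressions for the same permutation. Now use the interchange law.

For (d), one of the two braids $\beta_J,\beta_{\tilde J}$ is the other preceded by a positive crossing on $A$.

For (e), the first relation makes a braid depend only on its permutation. After conjugation we may assume the word is sorted. Its stabilizer is then generated by adjacent transpositions of equal letters. ∎

A *double ladder* is a sequence of down moves, followed by a positive permutation braid, followed by a sequence of up moves. There are finitely many from $u$ to $w$. They pass only through words of weight at most $|u|$ or at most $|w|$.

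**Proposition 4.** *The following hold in $\mathcal F$.*

(a) *Every map $T_u\to\ker p_w$ factors through $\mathsf u_w$.*

(b) *Double ladders span $\operatorname{Hom}(T_u,T_w)$.*

(c) *There is a map $r_w:Q_w\to P_w$, from a sum of words of weight less than $|w|$, such that $\mathsf u_wr_w=0$ and every $h:u\to P_w$ with $\mathsf u_wh=0$ factors through $r_w$.*

*Proof.* (a) Induct on the length $\ell$ of $w$. The case $\ell\le2$ follows from (2). Let $\ell\ge3$ and $\lambda=|w|$. By Lemma 1 we may assume $|u|<\lambda$.

For every word $w$ of weight $\lambda$, let $\bar H_w$ be $\operatorname{Hom}(T_u,T_w)$ modulo the maps factoring through $\mathsf u_w$. Maps factoring through an elementary split vanish in $\bar H_w$, by Lemma 3(b).

By (2), the maps $c^{\pm1}y$, $c_{ij}-c_{ji}^{-1}$ and $c_{ii}-1$ factor through splits. It follows that a crossing on $A$, applied after an up move on $J$, factors through up moves. Indeed, use Lemma 3(a) if $A=J$ or $A\cap J=\emptyset$, and Lemma 3(d) otherwise.

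So braids act on the $\bar H_w$. By Lemma 3(e), they identify all of them with one module $\bar H$. Summation gives a surjection $\Sigma:H\to\bar H$, where $H=\operatorname{Hom}(T_u,T^\lambda)$. By Proposition 2, it suffices to show that $\Sigma$ kills each $H_a$.

Let $h\in H_a$ have target $T^\mu\otimes T^{\mu'}$. Choose words $x,x'$ of weights $\mu,\mu'$, and maps $b:X^\mu\to x$ and $b':X^{\mu'}\to x'$ whose components are braids. Then $\Sigma h$ is represented by $(b\otimes b')h$, which is killed by $p_x\otimes p_{x'}$.

By Lemma 1 and induction, this map is a sum of maps factoring through $\mathsf u_x\otimes1$ and $1\otimes\mathsf u_{x'}$. The components of these are elementary splits followed by braids. Hence $\Sigma h=0$.

(b) Let $f:T_u\to T_w$, and induct on the sum of the heights of $|u|$ and $|w|$. If $|w|\not\le|u|$, then $p_wf=0$ and (a) applies. If $|u|\not\le|w|$, use the mirror image of (a). If $|u|=|w|$, subtract a multiple of a permutation braid to arrange $p_wf=0$, and again apply (a).

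(c) Use Lemma 1(a) to resolve $\ker p_w$, with first maps $\partial_1$ and $\partial_2$. By Lemma 1(b) and part (a), we can write $\mathsf u_w=\partial_1s$ and $\partial_1=\mathsf u_wt$. Put $r_w=(1-ts,\ t\partial_2)$. If $\mathsf u_wh=0$, then $sh=\partial_2h'$ for some $h'$, and $h=(1-ts)h+t\partial_2h'$. ∎

### The remaining relations

Each relation is attached to a word $x$ of length at most three. The symbol $(*)$ denotes a linear combination of webs all of whose words have weight less than $|x|$, chosen so that the relation holds in $\mathcal F$.

Such combinations exist by (2), its mirror image, and Proposition 4(b). They are found by solving a linear system in finitely many double ladders. Any solution may be used.

**(R1) Crossings, for $x=ij$.** With the sums taken over two-strand vertices,
$$c_{ij}-c_{ji}^{-1}=\sum y_\alpha(*)y'_\beta,\qquad c_{ii}-1=\sum y_\alpha(*)y'_\beta,$$
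$$c^{\pm1}y=\sum y_\alpha(*),\qquad y'c^{\pm1}=\sum(*)y'_\beta .$$

**(R2) Bigons and zigzags.** Let $f$ be an elementary split into $x$ and $g$ an elementary merge out of $x$. If they share a letter of $x$, then
$$gf=(*).$$

**(R3) Associativity.** Write $r_x$ and its mirror image $r'_x$ as matrices with entries $(*)$. Then
$$\mathsf u_xr_x=0,\qquad r'_x\mathsf d_x=0 .$$

Let $\mathcal W$ be the quotient of $\mathcal D$ by these finitely many relations. **Theorem A asserts that $\Phi:\mathcal W\to\mathcal F$ is an isomorphism.**

For $\mathfrak{sl}_2$, the split and merge are the cup and cap. Then (R1) contains the Kauffman bracket relation, and (R2) consists of the circle and zigzag relations.

## 4. Proof of Theorem A

Proposition 4(b) gives fullness, so it remains to prove faithfulness.

Order the dominant weights by height, breaking ties lexicographically. This total order $\preceq$ refines dominance, is compatible with addition, and has finite initial segments. Let $\mathcal W_\lambda(u,w)$ be the span in $\mathcal W$ of the webs all of whose words have weight $\preceq\lambda$. If $|u|,|w|\preceq\lambda$, it surjects onto $\mathcal F(u,w)$.

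We prove by induction on $\lambda$ that $\Phi$ is injective on every $\mathcal W_\lambda(u,w)$. For $\lambda=0$ the only web is the empty one.

Fix $\lambda\succ0$. Call a word *top* if its weight is $\lambda$, and *low* if its weight is $\prec\lambda$. A *low morphism* is a combination of webs passing only through low words. By induction, a low morphism is determined by its image under $\Phi$.

### Step 1. Removing peaks

Let $f$ be an up move on $J$ into a top word.

**Claim 1.** *If $g$ is an elementary merge, then $gf$ is low.*

Let $A$ be the set of positions used by $g$. If $A\cap J=\emptyset$, slide $g$ through $\beta_J^{-1}$ and interchange it with the split. If $A\subset J$, slide and use (R2).

Otherwise $|A|=2$ and $|A\cap J|=1$. By Lemma 3(a) and (c), we may restrict to the subword on $A\cup J$, which has length at most three. If $J$ is an interval there, use Lemma 3(b) and (R2).

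In the remaining case $J=\{1,3\}$. By Lemma 3(d), $f=\sigma f'$, where $\sigma$ is a crossing on $A$ and $f'$ is an up move on an interval. Absorb $\sigma$ into $g$ using (R1), and apply the previous case.

**Claim 2.** *If $\sigma$ is an elementary crossing with target $w$, then $\sigma f=\mathsf u_wh$ with $h$ low.*

Let $\sigma$ act on $A$. If $A\cap J=\emptyset$, slide. If $A=J$, slide and use (R1). Otherwise Lemma 3(d) handles one of the two crossings on $A$. By (R1), the other differs from it by terms consisting of a merge, a low morphism and a split. Claim 1 and Lemma 3(b) handle these.

Now let $u$ be low. Induction on the length of a web gives:

$$\text{each element of }\mathcal W_\lambda(u,w)\text{ is }\begin{cases}\text{low}&\text{if }w\text{ is low},\\ \mathsf u_wh\text{ with }h\text{ low}&\text{if }w\text{ is top}.\end{cases} \tag{3}$$

In particular, $\Phi$ is injective between low words.

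### Step 2. From low to top, when $\ell(\lambda)\le3$

Suppose $\Phi(\mathsf u_wh)=0$ with $h$ low. By Proposition 4 and induction, $h=r_wh'$ for some low $h'$. So $\mathsf u_wh=0$ by (R3).

### Step 3. From low to top, when $\ell(\lambda)\ge4$

Fix a low word $u$. Put $\tilde H=\mathcal W_\lambda(u,X^\lambda)$, and let $Z=\bigoplus_wZ_w$ be the kernel of $\Phi$ on $\tilde H$.

Every elementary merge kills $Z_w$, by injectivity between low words. By (R1) and Lemma 3(e), braids therefore identify all the $Z_w$ with one module $\bar Z$. Let $\Sigma:Z\to\bar Z$ be summation. It is surjective, so it suffices to prove $\Sigma=0$.

For a nonempty set of cuts $C$, let $\tilde H_C\subset\tilde H$ be spanned by the composites $(1\otimes f\otimes1)h$ such that:

* $h$ lies in $\mathcal W_\lambda$;
* $f\in\mathcal W_\mu(v,X^\mu)$, for some word $v$, has as its target one block of the cut;
* $p^\mu\Phi(f)=0$.

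Then $\tilde H_{ab}\subset\tilde H_a\cap\tilde H_b$. We establish three further properties, with $H_C$ as in Proposition 2 for $M=T_u$.

**(i) $\Phi(\tilde H_C)=H_C$.** Extend each $p^{\mu_j}$ to an admissible resolution by words of weight at most $\mu_j$. Apply Lemma 1(b), and lift the resulting maps using Proposition 4(b).

**(ii) $\tilde H=\sum_a\tilde H_a$.** An elementary split or crossing involves at most two letters of a top word, so it lies on one side of some cut $a$. Thus a web ending in an elementary split belongs to some $\tilde H_a$. So does $\sigma h-h$, for a web $h$ with top target and an elementary crossing $\sigma$. Every web from $u$ to a top word ends in a split followed by crossings, so the claim follows by telescoping.

**(iii) $\Sigma(Z\cap\tilde H_a)=0$.** Let $z\in Z\cap\tilde H_a$. We may assume its target is $X^\mu\otimes X^{\mu'}$. Choose $b:X^\mu\to x$ and $b':X^{\mu'}\to x'$ as in the proof of Proposition 4. Then $z'=(b\otimes b')z$ represents $\Sigma z$.

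Extend $p_x$ and $p_{x'}$ to admissible resolutions $Y_\bullet$ and $Y'_\bullet$ by sums of words. In positive degrees, take these words to have weights less than $\mu$ and $\mu'$, respectively.

Since $\mu,\mu'\prec\lambda$, induction lifts the resolutions to complexes in $\mathcal W_\mu$ and $\mathcal W_{\mu'}$. It also shows that each $bf$, with $f$ as in the definition of $\tilde H_a$, factors through $Y_1\to x$ in $\mathcal W_\mu$. The same holds in the second block.

Let $\partial$ be the differential of $Y_\bullet\otimes Y'_\bullet$. We have shown that $z'=\partial_1h$ for some $h$ in $\mathcal W_\lambda$. Since $\Phi(z')=0$, Lemma 1(b) gives a low $h'$ with $\Phi(h)=\Phi(\partial_2h')$. Both $h$ and $\partial_2h'$ go between low words, so they are equal. Therefore $z'=\partial_1\partial_2h'=0$.

Now let $z\in Z$, and use (ii) to write $z=\sum z_a$ with $z_a\in\tilde H_a$. By Proposition 2, the family $(\Phi z_a)$ is the boundary of an element of $\bigoplus H_{ab}$. Lift that element using (i), and subtract its boundary from $(z_a)$. The sum $z$ is unchanged, and now every $z_a$ lies in $Z$. By (iii), $\Sigma z=0$.

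Steps 2 and 3 prove injectivity from low words to top words. Their mirror images prove injectivity from top words to low words.

### Step 4. From top to top

A web between top words either is a braid or passes through a low word. By (R1), Lemma 3(e) and (3), every element of $\mathcal W_\lambda(w',w)$ therefore has the form
$$t\beta+\mathsf u_wh,\qquad t\in k,\quad h\in\mathcal W_\lambda(w',P_w),$$
where $\beta$ is a fixed braid.

Suppose $\Phi$ kills this element. Evaluating on $\eta_{w'}$ gives $t=0$. Lift $r_w$ to a low morphism. Proposition 4 and injectivity from top to low give $h=r_wh'$. Injectivity from low to top gives $\mathsf u_wr_w=0$. So the element is zero, and Theorem A is proved. ∎

**Remark (generic $q$).** Suppose $k$ is a field, $q$ is not a root of unity, and the $T_i$ are simple. Then (R3) is redundant in length three. Apart from isotopy, the only three-strand relation needed is zigzag removal.

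To see this, let $\ell(\lambda)=3$ and define $\tilde H$ and $Z$ as in Step 3. Pure braids act trivially on $Z$. The operator
$$\Theta=\prod_{\nu<\lambda}\bigl(\theta-q^{\chi(\nu)-\chi(\lambda)}\bigr)$$
commutes with braids, maps $\tilde H$ into $Z$, and acts on $Z$ by a nonzero scalar. By induction, every split has the form $(1-c_{ji}c_{ij})f$. Hence $\Theta$ kills $\tilde H$, and $Z=0$.

## 5. Proof of Theorem B

### A matrix model

From now on $v=-q$. Let $M$ have as its basis the $n\times N$ matrices of zeros and ones.

The algebra $U_q(\mathfrak{gl}_n)$ acts on one column, with $e_i$ moving a $1$ from row $i+1$ to row $i$, and $f_i$ moving it back. It acts on $M$ as the tensor product of columns $1,\dots,N$.

Similarly, $U_v(\mathfrak{gl}_N)$ acts on one row, with $E_j$ moving a $1$ from column $j+1$ to column $j$. It acts on $M$ as the tensor product of rows $n,n-1,\dots,1$, in that order. The two actions commute. This is quantum skew Howe duality, and it can be checked on $2\times2$ matrices. For both actions, transposition in the given basis is $\wp$.

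Take $N=2m$. A pair of columns is a copy of $\Lambda$. Explicitly, the basis vector $v_S$ of [BT1] has $i$th row $11,00,10,01$ according as $S\cap\{\pm i\}$ is $\{i\},\{-i\},\{\pm i\},\emptyset$. The remaining generator $e_n$ sends $00$ to $11$ in the last row, and $k_n$ acts on these by $q^{-2}$ and $q^2$. Thus $M=\Lambda^{\otimes m}$.

Let $U^\imath\subset U_v(\mathfrak{gl}_{2m})$ be generated by $E_j,F_j,K_j^{\pm1}$ for odd $j$, together with
$$B_j=F_j+q\,\mathsf T_{j-1}\mathsf T_{j+1}(E_j)K_j^{-1}\qquad(j\text{ even}).$$
Here $\mathsf T_i$ is Lusztig's automorphism, with $\mathsf T_i(E_j)=E_iE_j-v^{-1}E_jE_i$ for adjacent $i,j$. This is the ıquantum group of type AII.

Its modified integral form consists of those $x\in\dot U^\imath$ for which every $x1_\lambda$ lies in $\dot U_{\mathbb A}$. We use two results of Bao and Wang.

* The anti-involution $\wp$ preserves $U^\imath$ [BW1, Proposition 4.6], and hence preserves this integral form.
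* The integral form contains ıdivided powers $B_j^{(r)}$, which act as $F_j^{(r)}$ plus terms of smaller degree in $F_j$ [BW2, Section 5].

We check that $U^\imath$ commutes with $U_q(\mathfrak{sp}_{2n})$; compare [ST]. Its coproduct lies in $U^\imath\otimes U_v$, and $e_n,f_n$ involve only the last row. So it suffices to treat one row.

The odd generators clearly commute with $e_n,f_n$. The nonzero values of $B_2$ on four adjacent entries are
$$0100\mapsto0010,\quad0001\mapsto1000,\quad1101\mapsto1011,\quad0111\mapsto1110,$$
$$1100\mapsto1010,\quad0011\mapsto-q^2\,1010,\quad0101\mapsto0011-q^{-2}\,1100 .$$
This operator commutes with $e_n\otimes1+k_n\otimes e_n$ and with $k_n\otimes k_n$. By complete reducibility over $\mathbb Q(q)$, it also commutes with $f_n$.

### Reduction to two factors

By [BT1], $\Lambda^a$ is tilting with highest weight $\varpi_a$ for $a\le n$, and $\Lambda^{2n-a}\cong\Lambda^a$. Take $T_a=\Lambda^a$.

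In type C, $\mu\le\lambda$ implies $\ell(\mu)\le\ell(\lambda)$. Hence every generator goes between words of length at most two. Likewise, a double ladder between words of length at most $m$ passes only through such words. Trivial factors can be moved by operators on two adjacent factors.

Proposition 4(b) therefore shows that $\operatorname{End}_{U_k(\mathfrak{sp}_{2n})}(\Lambda^{\otimes m})$ is generated by operators on two adjacent factors. So we may assume $m=2$.

Endomorphism rings of tilting modules over $\mathbb A$ are free of finite rank and commute with base change. By Nakayama's lemma, we may also assume that $k$ is a field.

### Two factors

Let $\mathcal S$ be the image of the integral form. It is closed under transposition and contains the projections onto the summands $\Lambda^a\otimes\Lambda^b$.

The dominant weights of $M$ are $\nu=\varpi_a+\varpi_b$ with $n\ge a\ge b\ge0$, where $\varpi_0=0$. Let $\eta$ be the highest weight vector of $\Lambda^a\otimes\Lambda^b$. We claim that $\mathcal S\eta$ is the whole space $\mathrm{Sing}_\nu$ of singular vectors of weight $\nu$.

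Put $s=n-a$ and $t=a-b$. By (F1), $\dim\mathrm{Sing}_\nu$ is independent of $k$ and $q$. By classical Howe duality [Ho], it is the dimension of the simple $\mathfrak{sp}_4$-module of highest weight $(s+t,s)$, namely
$$d=\tfrac16(s+1)(t+1)(s+t+2)(2s+t+3).$$

The vector $\eta$ is the matrix with top-justified columns of heights $(a,n,b,n)$. Applying $E_1^{(s)}E_3^{(s+t)}$ gives the matrix $\eta'$ with heights $(n,a,n,b)$. Also $\eta'=F_2^{(s)}\eta^+$, where $\eta^+$ has heights $(n,n,a,b)$.

The vector $\eta^+$ generates the $\mathfrak{sl}_4$ Weyl module $\Delta(s\varpi_2+t\varpi_3)$ inside $M$. Recall that
$$\Delta(\kappa)=U^-\Big/\sum_i\sum_{r>\kappa_i}U^-F_i^{(r)}.$$
So the quotient of this Weyl module by $U^-\eta'$ is $\Delta((s-1)\varpi_2+t\varpi_3)$ as a $U^-$-module, or zero if $s=0$. Weyl's dimension formula now gives $\dim U^-\eta'=d$.

Grade $M$ by the number of ones in the last two columns. The span of the top-degree components of elements of $\mathcal S\eta$ contains $\eta'$. It is stable under $F_1^{(r)}$ and $F_3^{(r)}$, and the ıdivided powers show that it is stable under $F_2^{(r)}$. Thus $\dim\mathcal S\eta\ge d$, proving the claim.

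Let $f$ be a nonzero $U_k(\mathfrak{sp}_{2n})$-endomorphism of $M$. Let $\nu$ be the largest weight on which it is nonzero, in a total order refining dominance. Both $f$ and its transpose map $M_\nu$ into $\mathrm{Sing}_\nu$. Hence $f|_{M_\nu}$ is a combination of rank-one maps $\xi\,\xi'^{\,T}$ with $\xi,\xi'\in\mathrm{Sing}_\nu$.

Write $\xi=\phi\eta$ and $\xi'=\psi\eta$, where $\phi,\psi\in\mathcal S$ have source $\Lambda^a\otimes\Lambda^b$. Then $\phi\psi^T\in\mathcal S$ restricts to $\xi\,\xi'^{\,T}$ on $M_\nu$, and it vanishes on all weights not at most $\nu$. Subtracting and inducting gives $f\in\mathcal S$.

Finally, let $m$ be arbitrary and $k$ a field. Then $\Lambda^{\otimes m}$ is a full tilting module for the generalized $q$-Schur algebra of $\{\nu:\ell(\nu)\le m\}$. This algebra is quasi-hereditary [Do], so it equals its double centralizer on that module [Ri]. ∎

## 6. Proof of Theorem C

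Work over $\mathbb C(q)$, with $n\ge3$ and $v=-q$. Put
$$[s]=\frac{v^s-v^{-s}}{v-v^{-1}},\qquad\delta=\prod_{t=0}^{n-1}(v^t+v^{-t}).$$
Let $\mathcal W_D$ be the linear monoidal category generated by an object $S$ and morphisms
$$\gamma:S\to S,\qquad B:SS\to SS,\qquad\cup:\mathbf 1\to SS,\qquad\cap:SS\to\mathbf 1 .$$
For $-n\le s\le n$, write $\pi_s=\prod_{t\ne s}\frac{B-[t]}{[s]-[t]}$, with $t$ in the same range. Put $B_1=B\otimes1$ and $B_2=1\otimes B$. The relations are:

* **(D1)** $\prod_{s=-n}^n(B-[s])=0$.
* **(D2)** $B_a^2B_b-[2]B_aB_bB_a+B_bB_a^2=B_b$ for $\{a,b\}=\{1,2\}$.
* **(D3)** $\gamma^2=1$, $\ (\gamma\otimes1)B=-B(\gamma\otimes1)$, and $\gamma\otimes\gamma=\sum_s(-1)^s\pi_s$.
* **(D4)** $\cap\circ\cup=\delta$, $\ \cup\circ\cap=\delta\pi_n$, and both zigzags equal $1_S$.

The underlying duality is due to Wenzl [We]. The point here is that these relations are complete.

### The functor

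In the matrix model, a column is the spin module $S=S_+\oplus S_-$. The generators $e_n,f_n$ are the conjugates of $e_{n-1},f_{n-1}$ by the involution $\tau$ that flips every entry in the last row.

Let $\gamma$ act by $(-1)^{\text{number of ones}}$. On two columns, let
$$B=F+v^{-1}EK^{-1}.$$
Relation (D2) is the standard Serre relation for these coideal generators.

On one row, $B$ exchanges $10$ and $01$ and kills $00$ and $11$. Its coproduct is $B\otimes K^{-1}+1\otimes B$. So $B$ is symmetric and commutes with $\tau$. It therefore commutes with $U_q(\mathfrak{so}_{2n})$.

Add a row with a single $1$ to an eigenvector of eigenvalue $[s]$. On the resulting two-dimensional space, $B$ acts by
$$\begin{pmatrix}v^{-1}[s]&1\\1&v[s]\end{pmatrix},$$
which has eigenvalues $[s\pm1]$. This proves (D1) and (D3), and shows that $\pi_{n-r}$ has rank $\binom{2n}r$.

For $1\le r\le n-2$, the image of $\pi_{n-r}$ has highest weight $\varpi_r$. By its dimension, it is the $r$th fundamental representation. The other two fundamental representations are the images of $(1\pm\gamma)/2$.

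Index the rows by $t=n-i$, and set
$$\cup=\bigotimes_{t=0}^{n-1}(10+v^t\,01),\qquad\cap=\bigotimes_{t=0}^{n-1}\bigl(v^{-t}(10)^*+(01)^*\bigr).$$
These are right and left eigenvectors for the simple eigenvalue $[n]$, so they are module maps. Relation (D4) follows by a row-by-row check.

### The algebra on $m$ strands

Let $m\ge5$ and $\mathcal O=\mathbb C[v]_{(v-1)}$. Let $A_m$ be the $\mathcal O$-algebra generated by $B_1,\dots,B_{m-1}$, subject to (D1), (D2) and commutation of distant generators.

Filter $A_m$ by degree. Its associated graded algebra, reduced modulo $v-1$, is a quotient of
$$U(\mathfrak n^-_{\mathfrak{sl}_m})\Big/\sum_jU(\mathfrak n^-_{\mathfrak{sl}_m})F_j^{2n+1},$$
which is finite-dimensional. Applying Nakayama's lemma in each degree shows that $A_m$ is finite over $\mathcal O$.

At $v=1$, (D2) and distant commutation present $U(\mathfrak{so}_m)$. Thus $\bar A_m=A_m/(v-1)$ is a finite-dimensional quotient of $U(\mathfrak{so}_m)$, and is semisimple.

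By (D1), the highest weights of its simple modules have integer coordinates in $[-n,n]$. Each such weight is a sum of $n$ highest weights of $\Lambda(\mathbb C^m)$. So $\bar A_m$ acts faithfully on $\Lambda(\mathbb C^m)^{\otimes n}$, which is the matrix model at $v=1$.

A lift of a basis of $\bar A_m$ therefore spans $A_m$ and acts by linearly independent operators. Hence $A=A_m\otimes\mathbb C(q)$ acts faithfully on $S^{\otimes m}$.

Let $\gamma_1$ be $\gamma$ acting on the first factor. Since $\tau$ commutes with $A$ and anticommutes with $\gamma_1$, we obtain an injection
$$A\oplus\gamma_1A\hookrightarrow\operatorname{End}_{U_q(\mathfrak{so}_{2n})}(S^{\otimes m}). \tag{4}$$
By classical $(O_m,\mathfrak{so}_{2n})$ duality [Ho], the right side has the dimension of the span of $O_m$ acting on $\Lambda(\mathbb C^m)^{\otimes n}$. This is at most $2\dim\bar A_m$. So (4) is an isomorphism.

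### Arbitrary morphisms

We use ladderization, as in [CKM]. In both categories, morphisms $S^{\otimes a}\to S^{\otimes b}$ vanish unless $a\equiv b\pmod2$. Choose a large $m$ of that parity, and put
$$\iota_a=1\otimes\cup^{\otimes(m-a)/2},\qquad\epsilon_a=1\otimes(\cap/\delta)^{\otimes(m-a)/2}.$$
Then $\epsilon_a\iota_a=1$, so a morphism $f$ is recovered from the endomorphism $\iota_bf\epsilon_a$ of $S^{\otimes m}$. Fullness follows from (4).

For faithfulness, pad every elementary factor of $f\in\mathcal W_D$ in this way. A padded cup or cap is a multiple of a Temperley–Lieb diagram, and hence a polynomial in the $\pi_n(B_j)$. So $\iota_bf\epsilon_a$ is a polynomial in the $B_j$ and $\gamma_j$. By (D3), it lies in the image of $A\oplus\gamma_1A$. If $f$ acts by zero, then (4) gives $f=0$. ∎
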